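# Hennings–Lyubashenko invariants are semisimple invariants times homology, and the derived blocks of small quantum groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\mathcal C$ be a modular tensor category in characteristic zero, not necessarily semisimple. We construct a ribbon functor from $\mathcal C$ to a fusion category $\mathcal S$. It carries the Kerler–Lyubashenko theory of $\mathcal C$ to the Reshetikhin–Turaev theory of $\mathcal S$, tensored with $n$ copies of the homological Frohman–Nicas theory. In particular, every Hennings–Lyubashenko invariant is $|H_1|^n$ times a semisimple invariant. This answers a question of Kerler. For small quantum groups of any rank we identify $\mathcal S$ and $n$. We then determine the mapping class group representations on their derived block spaces in every genus, up to a summand of lower order in the cohomological degree.

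## 1. Introduction

Let $k$ be algebraically closed of characteristic zero. A *modular category* is a finite ribbon category over $k$ with nondegenerate braiding. Such a category $\mathcal C$ has a canonical Hopf algebra $L$, its coend, which produces:

- the Hennings–Lyubashenko invariant $\tau_{\mathcal C}$ of closed connected oriented 3-manifolds [Ly];
- the Kerler–Lyubashenko functor $J_{\mathcal C}$ on connected cobordisms [K3, BD];
- projective mapping class group representations on the *derived block spaces* $\mathcal Z^m(\Sigma_g)=\operatorname{Ext}^m_{\mathcal C}(\mathbf 1,L^{\otimes g})$ [LMSS1, SW]. Negron [Ne] has recently constructed a derived TQFT with such state spaces.

The basic question is what these contain beyond semisimple theories. Kerler asked whether a non-semisimple theory is "in some essential way" a semisimple theory tensored with a homological one [Oh, Problem 8.18]. Lentner, Mierach, Schweigert and Sommerhäuser [LMSS2] ask which new representations appear in higher cohomological degree.

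### Previous results

Put $h(M)=|H_1(M;\mathbb Z)|$ if this group is finite, and $h(M)=0$ otherwise.

For quantum $\mathfrak{sl}_2$, Kerler found a product structure in genus one and conjectured a relation with the Frohman–Nicas theory [K1, K2]. Chen, Kuppum and Srinivasan [CKS] proved $\tau_{\rm Hennings}=h\cdot\tau_{\rm WRT}$ for small quantum $\mathfrak{sl}_2$; see [CYZ, CK] for variants. In higher rank, Cheong, Doser, Gray and Sawin [CDGS] proved that the two invariants agree on integral homology spheres, leaving rational homology spheres open. We know of no previous result for general $\mathcal C$.

For derived blocks, [LMSS2] treats doubles of finite groups in positive characteristic, with explicit nonabelian computations for $S_3$ in genus one. For small quantum groups, [BL] describes the principal block in genus one as an algebra, and [LQ] computes the genus one representation for $\mathfrak{sl}_2$.

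### New results

Give $\mathrm{sVec}$ the ribbon structure with trivial twist, so that the odd line $\Pi$ has dimension $-1$. Call a ribbon fusion category *modular over* $\mathrm{sVec}$ if its transparent objects form this ribbon category. Such a category $\mathcal S$ has a Reshetikhin–Turaev invariant $\tau_{\mathcal S}$ of oriented manifolds, given by the usual surgery formula. If $\mathcal S=\mathcal S_0\boxtimes\mathrm{sVec}$, this is the invariant of the semisimple modular category $\mathcal S_0$.

Let $E$ be the exterior Hopf algebra on two odd generators. It defines the Frohman–Nicas theory $J_{\rm FN}$. The Hopf algebra $L_{\mathcal S}$ and the remaining notation are defined in §2.

**Theorem A.** *For every modular category $\mathcal C$ there are a ribbon fusion category $\mathcal S$, modular over $\mathrm{sVec}$, an integer $n\ge0$, and a $k$-linear ribbon functor $\Phi:\mathcal C\to\mathcal S$ such that*
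$$\Phi(L)\cong L_{\mathcal S}\otimes E^{\otimes n}$$
*as Hopf algebras with pairing, twist and integral. Consequently*
$$\Phi\circ J_{\mathcal C}\cong J_{\mathcal S}\otimes J_{\rm FN}^{\otimes n},\qquad \tau_{\mathcal C}(M)=h(M)^n\,\tau_{\mathcal S}(M)$$
*for every closed connected oriented 3-manifold $M$, where $0^0=1$. Moreover, $n=0$ if and only if $\mathcal C$ is semisimple.*

Now let $k=\mathbb C$. Let $\mathfrak g$ be a simple Lie algebra with $N$ positive roots and Weyl group $\mathsf W$. Let $q$ have odd order $\ell$, larger than the Coxeter number, prime to the index of connection, and prime to $3$ in type $G_2$. Let $u=u_q(\mathfrak g)$ be the small quantum group, and let $\mathcal S_0$ be the semisimplified category of tilting modules with weights in the root lattice.

Write $\mathcal V_g$ for the Witten–Reshetikhin–Turaev representation of $\mathcal S_0$ in genus $g$, and put
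$$W_g=\mathcal V_g\otimes(E^{\otimes g})^{\otimes N}\cong\mathcal V_g\otimes\Big(\textstyle\bigwedge H_1(\Sigma_g;\mathbb C)\Big)^{\otimes N}.$$
This is a projective mapping class group representation, $\mathbb Z/2$-graded by the parity in $E$.

**Theorem B.** *Let $\mathcal C=\operatorname{Rep}u$.*

1. *After an extension of scalars, Theorem A holds with $\mathcal S=\mathcal S_0\boxtimes\mathrm{sVec}$ and $n=N$. Thus, for all $M$,*
$$\tau_{\rm Hennings}(M)=h(M)^N\,\tau_{\rm WRT}(M).$$
2. *For every $g\geq1$ there are isomorphisms of projective mapping class group representations*
$$\mathcal Z^m(\Sigma_g)\cong\big(W_g^{\,m\bmod 2}\big)^{\oplus r_m}\oplus Y_m,$$
*where $r_m\sim|\mathsf W|\,(m/2)^{2N-1}/(2N-1)!$ and $\dim Y_m=O(m^{2N-2})$ as $m\to\infty$. In particular,*
$$\dim\mathcal Z^m(\Sigma_g)\sim\dim\mathcal V_g\cdot|\mathsf W|\cdot4^{N(g-1)}\,\frac{m^{2N-1}}{(2N-1)!}.$$

**Scope.** The functor $\Phi$ is in general neither exact nor faithful. Theorem A therefore does not determine the full state spaces, or the renormalized invariants of manifolds containing projective-labelled graphs. We do not claim that $\mathcal S$ always splits off $\mathrm{sVec}$. Characteristic zero is necessary: for the double of $\mathbb Z/p$ in odd characteristic $p$, the coend is a sum of copies of $\mathbf 1$ but is not cosemisimple.

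**Method.** We semisimplify $\mathcal C$, as in Kerler's question, and then de-equivariantize using Deligne's theorem (§4). The image of $L$ contains $L_{\mathcal S}$. Its orthogonal complement turns out to be commutative and cocommutative, hence of the form $k\Gamma\otimes\bigwedge V$ (§5). An identity for Sweedler powers of the cointegral (§3) forces $\Gamma=1$. Theorem B follows by applying the same argument to the derived category at the generic point of the nilpotent cone (§6).

## 2. The coend

An object also denotes its identity morphism. We write $c$ for the braiding and $\theta$ for the twist. Element and Sweedler notation abbreviates identities between morphisms. Unless a braiding is displayed, such computations are planar or move only transparent objects.

### 2.1. Structure maps

For the standard facts in this subsection see [Ly, TV]. Let $L=\int^XX^*\otimes X$, with dinatural maps $i_X$. Put
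$$\delta_X=(X\otimes i_X)(\mathrm{coev}_X\otimes X):X\to X\otimes L,\qquad\delta_{X,Y}=(X\otimes c_{L,Y}\otimes L)(\delta_X\otimes\delta_Y).$$
Then $L$ is a Hopf algebra $(\mu,\eta,\Delta,\varepsilon,S)$ with a pairing $\omega$ and a form $\vartheta$. These are characterized by requiring that $\delta_X$ is a right coaction, that $\delta_{\mathbf 1}=\eta$, and that
$$\begin{gathered}(X\otimes Y\otimes\mu)\delta_{X,Y}=\delta_{X\otimes Y},\qquad(X\otimes\vartheta)\delta_X=\theta_X,\\(X\otimes Y\otimes\omega)\delta_{X,Y}=(c_{Y,X}c_{X,Y})^{-1}.\end{gathered}\tag{1}$$
Equivalently, $\mu$ and $\omega$ are given by
$$\begin{aligned}\mu(i_X\otimes i_Y)&=i_{X\otimes Y}(c_{X^*\otimes X,Y^*}\otimes Y)=i_{Y\otimes X}(X^*\otimes c_{X,Y^*\otimes Y}),\\\omega(i_X\otimes i_Y)&=(\mathrm{ev}_X\otimes\mathrm{ev}_Y)(X^*\otimes c_{Y^*,X}c_{X,Y^*}\otimes Y).\end{aligned}\tag{2}$$
The pairing is nondegenerate because $\mathcal C$ is modular. It satisfies $\omega(1,x)=\omega(x,1)=\varepsilon(x)$ and
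$$\omega(x,yz)=\omega(x_2,y)\,\omega(x_1,z),\qquad\omega(xy,z)=\omega(y,z_1)\,\omega(x,z_2).\tag{3}$$
Rotating the clasp in (2), and using the twist axiom, gives respectively
$$\omega\,c_{L,L}\,(\theta_L\otimes L)=\omega,\qquad(\vartheta\mu)*\omega=\vartheta\otimes\vartheta,\tag{4}$$
where $*$ is convolution.

Define natural maps $a_Y:L\otimes Y\to Y$ and $a'_Y:Y\otimes L\to Y$ by
$$\mathrm{ev}_Y(a_{Y^*}\otimes Y)=\omega(L\otimes i_Y),\qquad a'_Y=(Y\otimes\omega)(\delta_Y\otimes L).\tag{5}$$
Put $\Omega_Y=(L\otimes a_Y)(\Delta\otimes Y)$ and $\Omega'_Y=(a'_Y\otimes L)(Y\otimes\Delta)$.

**Lemma 1.** *The following identities hold.*

(a) $c_{L,Y}=\Omega'_Y\,c_{Y,L}^{-1}\,\Omega_Y$.

(b) $\mu\,c_{L,L}^{-1}\,\Omega_L=\mu$.

(c) $\Delta=(L\otimes\mu)(c_{L,L}\otimes L)(L\otimes\delta_L)\Delta$.

*Proof.* By (2), $\Omega_Y$ is induced by $X^*\otimes c_{Y,X}c_{X,Y}$, and $\Omega'_Y$ is induced by $c_{X^*,Y}c_{Y,X^*}\otimes X$. Hence $c_{Y,L}^{-1}\Omega_Y$ is induced by
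$$(c_{Y,X^*}^{-1}\otimes X)(X^*\otimes c_{X,Y}).$$
This gives (a). Replace $Y$ by $Y^*\otimes Y$ in this expression, and compose with the first formula for $\mu(i_Y\otimes i_X)$. The result is the second formula for $\mu(i_X\otimes i_Y)$, which proves (b).

Naturality of $\delta$ with respect to the morphism $\delta_X$ gives $\delta_{X\otimes L}\delta_X=(\delta_X\otimes L)\delta_X$. Expanding by (1) gives (c). ∎

We use two standard results on Hopf algebras in braided tensor categories [BKLT]. One is the fundamental theorem of Hopf modules. The other says that integrals and cointegrals of a given handedness are unique up to scalars, and that nonzero ones pair nontrivially.

Write $[r]=\mathrm{id}^{*r}$ for the $r$-th Sweedler power. The identity is invertible in the finite-dimensional convolution algebra. Hence both $S=[-1]$ and $\eta\varepsilon=[0]$ are linear combinations of the $[r]$ with $r\ge1$. In particular, sub-bialgebras are Hopf subalgebras.

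### 2.2. The topological theories

The coend has a two-sided integral $\Lambda:\mathbf 1\to L$, and the Gauss sums $p_\pm=\vartheta^{\pm1}\Lambda$ are nonzero. We normalize by $p_+p_-=1$ and call $(L,\omega,\vartheta,\Lambda)$ the *Hopf datum* of $\mathcal C$.

The functor $J_{\mathcal C}$ is defined on connected cobordisms, with signature defect, between one-holed surfaces. It sends the genus $g$ surface to $L^{\otimes g}$. Its value on any cobordism is built from braidings and the maps of the Hopf datum by composition and tensor product [K3, BD]. Mapping classes act on $\mathcal Z^m(\Sigma_g)$ by postcomposition with the resulting automorphisms of $L^{\otimes g}$ [LMSS1, LMSS2].

Every closed $M$ is obtained by surgery on the closure of a framed pure braid $\beta$, say on $r$ strands. The braid gives a natural endomorphism of $X_1\otimes\dots\otimes X_r$, hence a form $\phi_\beta:L^{\otimes r}\to\mathbf 1$. By (1), this form is a convolution product of forms $\vartheta_i^{\pm1}$ and $\omega_{ij}^{\mp1}$. If the linking matrix has $b_+$ positive and $b_-$ negative eigenvalues, then
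$$\tau_{\mathcal C}(M)=p_+^{-b_+}p_-^{-b_-}\,\phi_\beta\,\Lambda^{\otimes r}.\tag{6}$$

We substitute two other Hopf data into the same formulas.

**The semisimple datum.** Let $\mathcal S$ be modular over $\mathrm{sVec}$. Let $\mathcal O$ represent its simple objects modulo $Y\sim\Pi\otimes Y$, and put
$$L_{\mathcal S}=\bigoplus_{Y\in\mathcal O}Y^*\otimes Y.$$
This object is universal for natural families $\delta$ with $\delta_{\Pi\otimes Y}=\Pi\otimes\delta_Y$, so (1) defines its structure maps. Its integral is a multiple of the Kirby colour $\sum_{Y\in\mathcal O}\dim(Y)\chi_Y$, where $\chi_Y$ is the partial trace of $\delta_Y$ over $Y$. This datum defines $J_{\mathcal S}$, and (6) becomes the Reshetikhin–Turaev formula for $\tau_{\mathcal S}$.

**The homological datum.** Let $E=\bigwedge(v,w)$, with $v,w$ odd and primitive. The pairing extends the symplectic form with $\omega(v,w)=1$. Then (4) forces $\vartheta(vw)=-1$, and we take $\Lambda=\sqrt{-1}\,vw$. Kerler [K2] identified the resulting theory, up to scalars, with the Frohman–Nicas theory. In particular, $E^{\otimes g}\cong\bigwedge H_1(\Sigma_g;k)$ as projective representations.

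Its closed invariant is $h(M)$. To see this, write the convolution algebra as $E^*=\bigwedge(x,y)$, with $\vartheta=\exp(xy)$. By (4), $\omega_{ij}^{-1}=\exp(x_iy_j+x_jy_i)$. Hence $\phi_\beta=\exp(\sum_{i,j}A_{ij}x_iy_j)$, where $A$ is the linking matrix, and
$$\phi_\beta\Lambda^{\otimes r}=p_+^r\det A.$$
Since $p_-=-p_+$, formula (6) gives $|\det A|=h(M)$.

If a Hopf datum is a tensor product with one factor in $\mathrm{sVec}$, every expression built from it factors accordingly. Thus the isomorphism of Hopf data in Theorem A implies both displayed consequences.

## 3. Sweedler powers of the cointegral

We identify a form $f:L\to\mathbf 1$ with the natural endomorphism $f_X=(X\otimes f)\delta_X$. Natural endomorphisms on projectives extend uniquely to $\mathcal C$. Write $\operatorname{ptr}_X$ for the left partial trace over $X$, and put $\chi_X=\operatorname{ptr}_X\delta_X:\mathbf 1\to L$.

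The projective objects of $\mathcal C$ carry a *modified trace* $t_P:\operatorname{End}(P)\to k$ [GKP, GR]. It is cyclic and satisfies $t_{X\otimes P}=t_P\circ\operatorname{ptr}_X$. For every $X$, it pairs $\operatorname{Hom}(X,P)$ and $\operatorname{Hom}(P,X)$ nondegenerately.

Choose dual bases $x_j\in\operatorname{Hom}(P,\mathbf 1)$ and $x^j\in\operatorname{Hom}(\mathbf 1,P)$, and put $\lambda_P=\sum_jx^jx_j$. For $f\in\operatorname{End}(P)$ we have
$$t_P(\lambda_Pf)=\operatorname{tr}\big(f\mid\operatorname{Hom}(P,\mathbf 1)\big).\tag{7}$$
By cyclicity and nondegeneracy, $\lambda_P$ is natural. It therefore defines a nonzero form $\lambda:L\to\mathbf 1$.

The image of every $\lambda_X$ is a sum of copies of $\mathbf 1$. Consequently
$$(\lambda_X\otimes L)\delta_X=\delta_X\lambda_X=\lambda_X\otimes\eta,$$
so $\lambda$ is a two-sided cointegral, and $\lambda\Lambda\ne0$. This description is as in [GR]. It also shows that $\lambda\eta\neq0$ exactly when the projective cover of $\mathbf 1$ splits, that is, when $\mathcal C$ is semisimple.

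The next proof uses the rotation operator familiar from higher Frobenius–Schur indicators [KSZ, KMN].

**Proposition 2.** *For every $r\ge1$ there is a linear combination $\kappa_r:\mathbf 1\to L$ of characters $\chi_X$ such that*
$$\lambda\circ[r]=\lambda\circ\mu\circ(\kappa_r\otimes L).$$

*Proof.* Let $P$ be the sum of the indecomposable projectives, one from each isomorphism class. We first claim that
$$\operatorname{ptr}_{P^{\otimes(r-1)}}\big((c_{P,P^{\otimes(r-1)}}\otimes L)\,\delta_{P^{\otimes r}}\big)=(\theta_P^{r-1}\otimes[r])\,\delta_P.\tag{8}$$
This is clear for $r=1$. For any $b:P\to P\otimes L$, naturality gives $c_{P\otimes L,P}(b\otimes P)=(P\otimes b)c_{P,P}$. Since $\operatorname{ptr}_Pc_{P,P}=\theta_P$, it follows that
$$\operatorname{ptr}_P\big((c_{P,P}\otimes\mu)(P\otimes c_{L,P}\otimes L)(b\otimes\delta_P)\big)=(P\otimes\mu)(b\theta_P\otimes L)\delta_P.$$
For $r\geq2$, expand $\delta_{P^{\otimes(r-1)}\otimes P}$ by (1) and trace out the first $r-2$ factors. By induction, the left side of (8) becomes the left side of this identity with $b=(\theta_P^{r-2}\otimes[r-1])\delta_P$. This proves (8).

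Put $\rho=(P^{\otimes(r-1)}\otimes\theta_P^{1-r})\,c_{P,P^{\otimes(r-1)}}$. For $f\in\operatorname{End}(P)$, equations (7) and (8) give
$$t_P\big((\lambda\circ[r])_P\,f\big)=\operatorname{tr}\big(\rho\,(P^{\otimes(r-1)}\otimes f)\mid\operatorname{Hom}(P^{\otimes r},\mathbf 1)\big).$$
The $r$-th power of $\rho\,(P^{\otimes(r-1)}\otimes f)$ is the product of the commuting operators $\rho^r$ and $f^{\otimes r}$. So the trace vanishes when $f$ is nilpotent.

Thus the left side is a linear form on the basic algebra $\operatorname{End}(P)$ that vanishes on the radical. It is therefore a linear combination of the forms $\operatorname{tr}(f\mid\operatorname{Hom}(P,U))$ with $U$ simple. By (7) and (1), each of these equals
$$t_{U^*\otimes P}\big(\lambda_{U^*\otimes P}(U^*\otimes f)\big)=t_P\big((\lambda\mu(\chi_{U^*}\otimes L))_P\,f\big).$$
Nondegeneracy of $t_P$ finishes the proof. ∎

## 4. Semisimple models

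**Definition.** Let $K\supseteq k$ be algebraically closed. Let $\mathcal A$ be a semisimple ribbon tensor category over $K$, possibly with infinitely many simple objects, containing $\mathrm{sVec}$ as a full transparent ribbon subcategory. A $k$-linear ribbon functor $\Phi:\mathcal C\to\mathcal A$ is a *model* if, with $H=\Phi(L)$:

- every object of $\mathcal A$ is a summand of a sum of objects $U\otimes\Phi(X)$, with $U\in\mathrm{sVec}$;
- there is a natural transformation $\delta_Y:Y\to Y\otimes H$ on $\mathcal A$ such that $\delta_{U\otimes\Phi X}=U\otimes\Phi(\delta_X)$.

An object $Y$ has *trivial coaction* if $\delta_Y=Y\otimes\eta$. The model is *reduced* if every such object lies in $\mathrm{sVec}$.

In a model, $H$ inherits the Hopf datum and cointegral of $L$, for which we keep the same letters. The pairing remains nondegenerate. Define $i_Y$ from $\delta_Y$ by duality, and define $a_Y,a'_Y$ by (5).

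Formulas (1)–(5) and Lemma 1 then hold for all objects of $\mathcal A$. Indeed, they are natural, and they hold on $U\otimes\Phi(X)$ because $U$ is transparent with trivial twist. However, $H$ need not be the coend of $\mathcal A$.

Let $B\subseteq H$ be the sum of the images of all $i_Y$. By (1), it is a sub-bialgebra, hence a Hopf subalgebra.

**Lemma 3.** *In any model, $B$ has a two-sided cointegral $\lambda_0$ with $\lambda_0(1)=1$. The map $p_Y=(Y\otimes\lambda_0)\delta_Y$ is the projection onto the largest subobject of $Y$ with trivial coaction.*

*Proof.* Right $B$-comodules in $\mathcal A$ form a tensor category. The cofree comodule $B$ is injective, since $\mathcal A$ is semisimple. It is therefore projective [EGNO, Proposition 6.1.3].

Since $B$ has finite length, there is a comodule epimorphism
$$\mathbf 1\oplus\bigoplus_{Y\in I}Y^*\otimes Y\longrightarrow B.$$
Here $I$ is a finite set of simple objects with nontrivial coaction, and $B$ coacts on the second factors only. Choose a comodule section $s$.

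A comodule map $\mathbf 1\to Y^*\otimes Y$ amounts to a map from $Y$ with trivial coaction to $(Y,\delta_Y)$. For $Y\in I$, it must vanish. Hence $s\eta$ lands in the first summand. The first component $\lambda_0$ of $s$ is thus a comodule map with $\lambda_0\eta=1$.

Colinearity gives $(p_Y\otimes H)\delta_Y=p_Y\otimes\eta$. So $p_Y=0$ for simple $Y$ with nontrivial coaction, while $p_Y=\mathrm{id}$ when the coaction is trivial. Then also $\delta_Yp_Y=p_Y\otimes\eta$ for every $Y$, so $\lambda_0$ is two-sided. ∎

**Proposition 4.** *Every modular category has a reduced model over $k$.*

*Proof.* Let $\overline{\mathcal C}$ be the quotient by negligible morphisms. It is a semisimple ribbon category [EO]. The quotient functor is full, so $\delta$ descends, and $\mathcal A_1=\overline{\mathcal C}\boxtimes\mathrm{sVec}$ is a model.

Frobenius–Perron dimensions in $\mathcal C$ bound lengths in $\mathcal A_1$. Thus each $X\in\mathcal A_1$ has a constant $d_X$ such that any tensor product of $s$ factors $X$ or $X^*$ has length at most $d_X^s$.

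Let $\mathcal E\subseteq\mathcal A_1$ consist of the objects with trivial coaction. By (1), it is a transparent tensor subcategory with trivial twist. By the growth bound and Deligne's theorem, there is a symmetric tensor functor $F:\mathcal E\to\mathrm{sVec}$. See [De], and [Co] for categories that are not finitely generated.

Let $O$ be the ind-object of $\mathcal E$ representing $Y\mapsto\operatorname{Hom}(FY,\mathbf 1)$. It is a commutative algebra, transparent and with trivial twist. Hence the free $O$-modules on objects of $\mathcal A_1$ form a ribbon category $\mathcal A_2$, with
$$\operatorname{Hom}_{\mathcal A_2}(X,Y)=\operatorname{Hom}(X,O\otimes Y)=\operatorname{Hom}\big(F((X\otimes Y^*)_{\mathcal E}),\mathbf 1\big).$$
The subscript denotes the largest subobject in $\mathcal E$. These spaces are finite-dimensional. The full subcategory of $\mathcal A_2$ on the objects of $\mathcal E$ is equivalent to $\mathrm{sVec}$ through $F$. Since $O$ has trivial coaction, $\delta$ remains natural on $\mathcal A_2$.

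We check that $\mathcal A_2$ has moderate growth. For $Y\in\mathcal E$, decompose $Y^{\otimes s}$ into Schur functors. The total dimension of a degree $s$ Schur functor of the super vector space $FY$ is bounded by a polynomial $Q(s)$. Hence
$$(\dim_kFY)^s\le Q(s)\operatorname{length}(Y^{\otimes s}).$$
Take $Y=(X^{\otimes r}\otimes X^{*\otimes r})_{\mathcal E}$ and let $s\to\infty$. This gives $\dim\operatorname{End}_{\mathcal A_2}(X^{\otimes r})\le d_X^{2r}$.

Etingof and Penneys proved that in a Karoubian rigid braided category with such growth, nilpotent endomorphisms have trace zero, so that the quotient by negligible morphisms is semisimple [EP, Corollaries 1.5 and 1.7]. Let $\mathcal A$ be this quotient of the Karoubi envelope of $\mathcal A_2$. It is again a model.

Finally, let $Y\in\mathcal A$ be simple with trivial coaction. It is a summand of the image of a simple $X\in\mathcal A_1$. Take $\lambda_0$ from Lemma 3 for $\mathcal A_1$ and extend it to $H$. Its image in $\mathcal A$ defines a natural endomorphism that is the identity on $Y$. Thus $p_X\neq0$, so $X\in\mathcal E$ and $Y\in\mathrm{sVec}$. ∎

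## 5. The structure theorem

**Theorem 5.** *In every reduced model, $\mathcal A$ is a fusion category, modular over $\mathrm{sVec}$, and $H\cong L_{\mathcal A}\otimes E^{\otimes n}$ as Hopf data for some $n\geq0$.*

### Step 1. The subalgebra $B$ is $L_{\mathcal A}$

Let $\mathcal O$ represent the simple objects modulo $\Pi$. Simple objects have nonzero dimension, so $Y\not\cong\Pi\otimes Y$.

For $Y,Y'\in\mathcal O$, Lemma 3 and reducedness show that $p_{Y\otimes Y'^*}$ vanishes unless $Y=Y'$. In that case it is $(\dim Y)^{-1}$ times evaluation followed by coevaluation.

By (2), the pairing $\lambda_0\mu(i_Y\otimes i_{Y'^*})$ therefore vanishes for $Y\ne Y'$. For $Y=Y'$ it is a nonzero multiple of two evaluations, composed with braidings and twists, and so is nondegenerate.

Hence $\bigoplus i_Y$ is a monomorphism on every finite subset of $\mathcal O$. As $H$ has finite length, $\mathcal O$ is finite, and
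$$B\cong\bigoplus_{Y\in\mathcal O}Y^*\otimes Y.$$
By (1), this identifies the Hopf structure, pairing and twist with those of §2.2.

### Step 2. Orthogonal complements

By (3), $x\leftharpoonup y=x_1\,\omega(x_2,y)$ is a right action of $H$ on itself. By (4), the left and right annihilators of a subobject under $\omega$ agree. For a Hopf subalgebra $D\subseteq H$, put $D^+=D\cap\ker\varepsilon$, and let $D^\perp$ be the annihilator of $D^+H$.

**Lemma 6.** *$D^\perp$ is a Hopf subalgebra and equals the subobject of $D$-invariants under $\leftharpoonup$. Moreover, $D^{\perp\perp}=D$.*

*Proof.* Lemma 1(b) and the naturality of $c^{-1}\Omega$ give $HY\subseteq YH$ for every subobject $Y\subseteq H$. So $I=D^+H$ is a two-sided ideal. It is also a coideal, because $D^+$ is. Its annihilator is therefore a sub-bialgebra, hence a Hopf subalgebra. The description by invariants follows from $\omega(x\leftharpoonup d,y)=\omega(x,dy)$.

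We have $\omega=\varepsilon\otimes\varepsilon$ on $D\otimes D^\perp$, so $D\subseteq D^{\perp\perp}$. Conversely, on the $D^\perp$-invariants, the map $x\mapsto\Delta x-x\otimes1$ takes values in $H\otimes I$. Consider
$$\psi:H\otimes H\to H\otimes_DH,\qquad x\otimes y\mapsto xS(y_1)\otimes y_2.$$
For $T=(S\otimes H)\Delta$, the Hopf axioms give
$$T\mu=(\mu\otimes\mu)(c_{H\otimes H,H}\otimes H)(T\otimes T).$$
Thus $T(dy)=S(y_1)S(d_1)\otimes d_2y_2$, where $d_1$ and $d_2$ cross $y_1$ together. It follows that $\psi(x\otimes dy)=\varepsilon(d)\psi(x\otimes y)$, so $\psi$ kills $H\otimes I$. On $D^{\perp\perp}$ we obtain
$$1\otimes x=x\otimes1\quad\text{in }H\otimes_DH.$$

In the tensor category of right $D$-modules, $D$ is projective and hence injective. So there is a right $D$-linear retraction $\pi:H\to D$. Applying $x\otimes y\mapsto\pi(x)y$ gives $x=\pi(x)$ on $D^{\perp\perp}$. ∎

### Step 3. The complement of $B$

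Put $Z=B^\perp$. We show that $Z$ is central, lies in $\mathrm{sVec}$, and is cocommutative.

Every $i_Y$ lands in $B$. By (5), $Z$ therefore acts through $\varepsilon$ under both $a_Y$ and $a'_Y$. Since $Z$ is a subcoalgebra, $\Omega_Y$ is the identity on $Z\otimes Y$, and $\Omega'_Y$ is the identity on $Y\otimes Z$. Lemma 1(a) gives $c_{Z,Y}=c_{Y,Z}^{-1}$, so $Z$ is transparent.

Restricting Lemma 1(b) to $Z\otimes H$ shows that $Z$ is central. Restricting it to $H\otimes Z$ then gives $\mu\Omega_Z=\mu$, that is,
$$x_1\,a_Z(x_2\otimes z)=xz.$$
Convolving on the left with $S$ yields $a_Z=\varepsilon\otimes Z$.

Write $Z=Y^*$. By (5) and the nondegeneracy of $\omega$, we get $i_Y=\eta\,\mathrm{ev}_Y$. So $Y$ has trivial coaction. Since the model is reduced, $Y$ and $Z$ lie in $\mathrm{sVec}$. In particular $\delta_Z$ is trivial, and Lemma 1(c) gives $\Delta=c\Delta$ on $Z$.

By Kostant's theorem [Ko], a finite-dimensional cocommutative Hopf superalgebra over $K$ is $K\Gamma\ltimes\bigwedge V$. Here $\Gamma$ is its group of group-like elements and $V$ is its space of odd primitives. As $Z$ is also commutative,
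$$Z=K\Gamma\otimes E_V,\qquad E_V=\textstyle\bigwedge V,$$
with $\Gamma$ finite abelian.

### Step 4. Splitting off the exterior algebra

By (4), $\omega$ is skew-symmetric on $V$. Suppose that $v\in V$ satisfies $\omega(v,V)=0$. Parity gives $\omega(v,\Gamma)=0$, so $\omega(v,Z)=0$ by (3). Hence
$$v\leftharpoonup z=\varepsilon(z)v+\omega(v,z)1=\varepsilon(z)v.$$
Lemma 6 gives $v\in Z^\perp=B$. The cointegral identity for $\lambda_0$, applied to the primitive element $v$, reads $v+\lambda_0(v)1=\lambda_0(v)1$. Thus $v=0$.

So $V$ is symplectic, of some dimension $2n$. By (3), $\omega$ pairs different exterior powers trivially, and it pairs $\bigwedge^jV$ with itself by a signed determinant. It is therefore nondegenerate on $E_V$.

The formula $\omega(\pi(x),e)=\omega(x,e)$, for $e\in E_V$, now defines a Hopf algebra retraction $\pi:H\to E_V$. Its right coinvariants are the $E_V$-invariants under $\leftharpoonup$. They form the Hopf subalgebra $B'=E_V^\perp$, which contains $B$.

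By the fundamental theorem of Hopf modules, multiplication is an isomorphism
$$B'\otimes E_V\xrightarrow{\ \sim\ }H.\tag{9}$$
It is an isomorphism of Hopf algebras, because $E_V$ is central and transparent.

Between the two factors, $\omega$ equals $\varepsilon\otimes\varepsilon$. By (3) and (4), both $\omega$ and $\vartheta$ are therefore the tensor products of their restrictions. For the same reason, a symplectic basis of $V$ identifies $(E_V,\omega,\vartheta)$ with $E^{\otimes n}$.

### Step 5. The group $\Gamma$ is trivial

The group $\Gamma$ acts on $H$ through $\leftharpoonup$ by algebra automorphisms. It preserves $B'$ and fixes $B$ and $E_V$ pointwise. It also preserves the cointegral $\lambda$, since
$$\lambda(x_1)\,\omega(x_2,\gamma)=\lambda(x).$$

Averaging over $\Gamma$ gives a left colinear map $\mathrm{Av}:B'\to Z^\perp=B$. So $\lambda'=\lambda_0\circ\mathrm{Av}$ is a cointegral of $B'$ with $\lambda'(1)=1$.

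The form $\lambda$ is nonzero on $H$, because $\lambda\Lambda\ne0$. By uniqueness of cointegrals,
$$\lambda=\lambda'\otimes\lambda_V,\tag{10}$$
where $\lambda_V$ is a nonzero form supported on $\bigwedge^{2n}V$. The Sweedler power $[r]$ acts on $\bigwedge^jV$ by $r^j$. Consequently
$$\lambda\circ[r]=r^{2n}\,(\lambda'\circ[r])\otimes\lambda_V.$$

For $r\ge1$, Proposition 2 writes the left side as $x\mapsto\lambda(\Phi(\kappa_r)x)$. Here $\Phi(\kappa_r)$ lies in $B$, being a combination of characters. So this form is $\Gamma$-invariant. Dividing by $r^{2n}$, we find that $\lambda'\circ[r]$ is $\Gamma$-invariant for every $r\ge1$.

But $[0]$ is a linear combination of these $[r]$. Hence $\lambda'\circ[0]=\varepsilon|_{B'}$ is $\Gamma$-invariant too. Explicitly,
$$\omega(x,\gamma)=\varepsilon(x\leftharpoonup\gamma)=\varepsilon(x)\quad\text{on }B'.$$
The same equality holds on $E_V$, and so on $H$ by (9). Nondegeneracy gives $\gamma=1$.

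### Step 6. Conclusion

Now $Z=E_V$, so $B'=Z^\perp=B$. By (9), $H\cong B\otimes E^{\otimes n}$, and $\omega$ is nondegenerate on $B$.

If $Y\in\mathcal A$ is transparent, (2) shows that $i_Y-\eta\,\mathrm{ev}_Y$ pairs trivially with $B$. Hence $Y$ has trivial coaction and lies in $\mathrm{sVec}$. Thus $\mathcal A$ is modular over $\mathrm{sVec}$.

By uniqueness of integrals, $\Lambda$ is the tensor product of the chosen integral of $E^{\otimes n}$ with an integral of $B$. Gauss sums multiply, so the latter integral also satisfies $p_+p_-=1$. This proves Theorem 5. ∎

**Proof of Theorem A.** Apply Theorem 5 to the model of Proposition 4, and use §2.2. By (10), $n=0$ exactly when $\lambda\eta\ne0$. By §3, this holds exactly when $\mathcal C$ is semisimple. ∎

## 6. Small quantum groups

Let $\mathcal C=\operatorname{Rep}u$, which is modular [Ly]. Let $\operatorname{Rep}U$ be the category of finite-dimensional modules over Lusztig's quantum group with weights in the root lattice. Restriction to $u$ is a ribbon functor. Let $\mathcal P$ be the set of root lattice weights in the interior of the fundamental alcove.

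We use the following known results.

**(Q1)** Tilting modules are closed under tensor products and duals, and generate $D^b(\operatorname{Rep}U)$. The non-negligible indecomposable ones are the simple modules $T_\nu$ with $\nu\in\mathcal P$. The negligible ones form a tensor ideal, with quotient $\mathcal S_0$ [An].

Every simple $u$-module is a summand of a restriction from $\operatorname{Rep}U$. This follows from Lusztig's tensor product theorem, because $\ell$ is prime to the index of connection. Thus restricted tilting modules generate $D^b(\mathcal C)$ as a thick subcategory.

**(Q2)** Among the $T_\nu$ with $\nu\in\mathcal P$, only $T_0=\mathbf 1$ lies in the principal block of $u$. This is the linkage principle. Indeed, if $\nu=w\cdot0+\ell\xi$ lies in the root lattice, so does $\xi$. Then $\nu$ is in the affine Weyl group orbit of $0$, and hence $\nu=0$.

**(Q3)** The ring $R=\operatorname{Ext}^*_u(\mathbf 1,\mathbf 1)$ is the coordinate ring of the nilpotent cone $\mathcal N$, with generators in degree $2$. Every $\operatorname{Ext}^*_u(X,Y)$ is a finitely generated $R$-module [GK, MPSW]. The cone is irreducible, of dimension $2N$ and degree $|\mathsf W|$.

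**(Q4)** If $T$ is a negligible tilting module, then $\operatorname{Ext}^*_u(\mathbf 1,T)$ is a torsion $R$-module. This follows from Bezrukavnikov's description of its support by two-sided cells [Be, §3.2]: the regular nilpotent orbit corresponds to the cell of the identity. Outside the principal block the cohomology vanishes.

**(Q5)** For the principal block $u_0$ and the Springer resolution $\widetilde{\mathcal N}$,
$$HH^s(u_0)\cong\bigoplus_{i+j+d=s}H^i\big(\widetilde{\mathcal N},\textstyle\bigwedge^jT\widetilde{\mathcal N}\big)^d.$$
Here $d$ is the dilation weight, normalized so that linear functions on $\mathcal N$ have weight $2$ [BL].

### 6.1. The generic point is a reduced model

Let $\mathbb F$ be obtained from $R$ by inverting all nonzero homogeneous elements. Let $K_0$ be its degree zero part, and let $K$ be an algebraic closure of $K_0$.

As in central localization [Ba], define a category $\mathcal D$ with the objects of $D^b(\mathcal C)$ and with
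$$\operatorname{Hom}_{\mathcal D}(X,Y)=\big(\operatorname{Hom}^*(X,Y)\otimes_R\mathbb F\big)^0.$$
The braiding identifies the left and right tensor actions of $R$. Hence the ribbon structure of $D^b(\mathcal C)$ passes to $\mathcal D$. Put $\mathcal A=\mathcal D\otimes_{K_0}K$.

**Proposition 7.** *There is a ribbon equivalence $\mathcal A\simeq(\mathcal S_0)_K\boxtimes\mathrm{sVec}$, and $\Phi:\mathcal C\to\mathcal A$ is a reduced model.*

*Proof.* If $T$ is negligible tilting, so is $T\otimes T^*$. By (Q4), $T$ vanishes in $\mathcal D$. Decomposing $T_{\nu'}\otimes T_\nu^*$ and using (Q1), (Q2) and (Q4), we obtain
$$\operatorname{Hom}^*(T_\nu,T_{\nu'})\otimes_R\mathbb F=\begin{cases}\mathbb F&\nu=\nu',\\0&\nu\ne\nu'.\end{cases}\tag{11}$$

Let $X\in D^b(\mathcal C)$. For each $\nu$, choose homogeneous elements of $\operatorname{Hom}^*(T_\nu,X)$ that form a basis over $\mathbb F$. By (Q3), there are finitely many. They define a morphism
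$$f:\bigoplus_jT_{\nu_j}[-d_j]\to X.$$
By (11), $\operatorname{Hom}^*(T,f)\otimes_R\mathbb F$ is invertible for every tilting module $T$. By (Q1) and the five lemma, the same holds for every $T\in D^b(\mathcal C)$. Hence $f$ is invertible in $\mathcal D$.

Since $\mathbf 1[2]\cong\mathbf 1$ in $\mathcal D$, this category is semisimple, with pairwise distinct absolutely simple objects $T_\nu$ and $T_\nu[1]$. The object $\mathbf 1[1]$ is transparent, with twist $1$ and self-braiding $-1$. It therefore generates $\mathrm{sVec}$ in $\mathcal A$. The functor from tilting modules factors through $\mathcal S_0$, giving the asserted equivalence.

Apply $\delta$ degreewise to complexes. It is natural on $D^b(\mathcal C)$ and compatible with shifts, so it is natural on $\mathcal A$. Thus $\Phi$ is a model.

Let $e:L\to\mathbf 1$ correspond to the projection onto the principal block. It acts as the identity on every object with trivial coaction. By (Q2), it acts as zero on $T_\nu$ and $T_\nu[1]$ for $\nu\ne0$. So the model is reduced. ∎

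### 6.2. Proof of Theorem B(1)

Theorem 5 gives
$$\Phi(L)\cong L_{\mathcal S_0}\otimes E^{\otimes n}\quad\text{in }\mathcal A.\tag{12}$$
It remains to find $n$.

Let $L^0$ be the image of $(L\otimes e)\Delta$. Its dual is $u_0$ with the adjoint action, so $HH^*(u_0)\cong\operatorname{Ext}^*_u(L^0,\mathbf 1)$.

By (12), the convolution algebra $\operatorname{Hom}(\Phi L,\mathbf 1)$ is the tensor product of $K^{\mathcal P}$ with the even part of an exterior algebra. The second factor is local, so the idempotent $\Phi(e)$ lies in $K^{\mathcal P}$. By (Q2), it is the characteristic function of $0$. Hence $\Phi(L^0)\cong E^{\otimes n}$, and $HH^*(u_0)$ has rank $4^n$ over $R$.

The Springer map is proper and birational. So the right side of (Q5), summed over $s$, is a finitely generated graded $\mathbb C[\mathcal N]$-module of rank
$$\sum_j\binom{2N}{j}=4^N.$$
The Hilbert series of a finitely generated graded $R$-module determines its rank. Therefore $n=N$. ∎

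### 6.3. Proof of Theorem B(2)

Fix $\epsilon\in\{0,1\}$, and put
$$\mathcal M=\bigoplus_j\mathcal Z^{2j+\epsilon}(\Sigma_g),\qquad W=W_g^\epsilon.$$
Fix expressions in the Hopf datum for generators of the mapping class group. They act $R$-linearly on $\mathcal M$ and linearly on $W$. Below, "equivariant" refers to these operators.

The definition of $\mathcal A$ and (12) give equivariant isomorphisms
$$(\mathcal M\otimes_R\mathbb F)^\epsilon\otimes_{K_0}K=\operatorname{Hom}_{\mathcal A}\big(\mathbf 1[-\epsilon],\Phi(L)^{\otimes g}\big)\cong W\otimes_{\mathbb C}K.$$
By the Noether–Deuring theorem, such an isomorphism already exists over $K_0$. So there is a homogeneous equivariant isomorphism $\mathcal M\otimes_R\mathbb F\cong W\otimes_{\mathbb C}\mathbb F$.

Since $\mathcal M$ is finitely generated, clearing denominators gives homogeneous equivariant $R$-linear maps
$$W\otimes R\xrightarrow{\ \alpha\ }\mathcal M\xrightarrow{\ \beta\ }W\otimes R$$
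that are invertible over $\mathbb F$. They satisfy $\beta\alpha=\mathrm{id}\otimes f$ for some nonzero homogeneous $f\in R$. To obtain $\alpha$, first map to $\mathcal M$ modulo torsion, and then multiply by a nonzero homogeneous element that annihilates the torsion.

Multiplication by $f$ is injective on $R$. In each degree, $\mathrm{id}_W\otimes f$ therefore has an equivariant left inverse, and so does $\alpha$. If $\alpha$ has degree $a$, then for $m\equiv\epsilon\pmod2$ we obtain
$$\mathcal Z^m(\Sigma_g)\cong(W\otimes R^{m-a})\oplus(\operatorname{coker}\alpha)^m.$$

The cokernel is finitely generated and torsion, so its Hilbert function is $O(m^{2N-2})$. By (Q3),
$$r_m=\dim R^{m-a}\sim|\mathsf W|\,\frac{(m/2)^{2N-1}}{(2N-1)!}.$$
Finally, $\dim W=2^{2Ng-1}\dim\mathcal V_g$, which gives the dimension formula. ∎
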